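\documentclass[12pt]{article}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{hyperref}

\newcommand{\Z}{{\bf Z}}
\newcommand{\Q}{{\bf Q}}
\newcommand{\R}{{\bf R}}
\newcommand{\F}{{\bf F}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\rk}{rk}

\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma2}{Lemma}[section]
\newtheorem{proposition2}[lemma2]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\begin{document}
\title{The size of cyclotomic $\lambda$-invariants}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We bound the Iwasawa $\lambda$-invariant of the $p$-adic $L$-function of a
Dirichlet character of conductor $d$ or $dp$, where $p$ is an odd prime not
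dividing $d$. For fixed $p$, we show that it is $O(d)$. The exponent previously
known was $\varphi(p-1)$, and the exponent $1$ is optimal under the standard
conjecture on the least prime in a progression. For fixed $d$, we lower the known
bound from a power of $p^{\varphi(p-1)}$ to a power of $(\log p)^{\varphi(p-1)}$.
\end{abstract}

\section{Introduction}

Let $p$ be an odd prime, let $d$ be a positive integer prime to $p$, and let
$\theta$ be a nontrivial even Dirichlet character of conductor $d$ or $dp$ with
values in $\overline{\Q}_p$. The $p$-adic $L$-function of $\theta$ is given by a
power series $f(T,\theta)$ with integral coefficients, through the formula
$$
  L_p(s,\theta) = f((1+dp)^s-1,\theta).
$$
Ferrero and Washington \cite{fw} proved that this series has nonzero reduction
modulo the maximal ideal. The order of vanishing of the reduction at $T=0$ is the
invariant $\lambda(\theta)$. It counts the zeros of $f(T,\theta)$ in the open unit
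disk, and sums of such invariants govern the growth of relative class numbers in
the cyclotomic $\Z_p$-extensions of abelian fields. We are concerned with the
problem of how large $\lambda(\theta)$ can be in terms of $d$ and $p$.

Set $m = \varphi(p-1)$, where $\varphi$ is Euler's function. The proof in
\cite{fw} is effective, and a far smaller bound was extracted by Rosenberg
\cite{rosenberg} from the proof of Sinnott \cite{sinnott}. Angl\`es
\cite[Theorem 4.5]{angles} improved this to
$$
  \lambda(\theta) < \Bigl(\frac{p-1}{2}\,\varphi(d)\Bigr)^m .
$$
For $d = 1$, Jin and Lee \cite{jinlee} have recently replaced the right-hand side
by $((p-1)^2/4m)^{m/2}$. The latter two bounds come from estimating the norm of
an element of a cyclotomic field of degree $m$, which accounts for the exponent
$m$ on both $d$ and a power of $p$.

Our main result, Theorem \ref{linear}, removes this exponent from $d$. It states
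that
$$
  \lambda(\theta) < 2^{10p}\, d + 2^{11pm}.
$$
A bound linear in $d$ is new for every $p \ge 5$. It implies that an abelian
field $F$ of conductor $f_F$ has cyclotomic $\lambda$-invariant
$O_p([F:\Q]f_F)$ (Corollary \ref{fields}). Moreover, the exponent of $d$ cannot
be lowered any further, provided that the least prime congruent to $1$ modulo
$p^n$ has its conjectured size $p^{n+o(n)}$ (Proposition \ref{sharp}). In the
other direction, Theorem \ref{prime} gives
$$
  \lambda(\theta) < \bigl(180\, d \log_2^2(4p)\bigr)^m .
$$
For fixed $d$, this is $\exp(O(m\log\log p))$, while the logarithms of the two
earlier bounds are of order $m \log p$.

Both proofs start from the fact, recalled in Section \ref{prelim}, that a large
$\lambda$-invariant forces a linear relation modulo $p$ among the dilates of a
Bernoulli distribution by the $(p-1)$th roots of unity. In Section
\ref{primeaspect}, we contradict the relation as Ferrero and Washington do, by
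finding two points at which exactly one of its terms differs. The new ingredient
there is the use of the reverse Minkowski theorem of Regev and
Stephens-Davidowitz \cite{rsd} to find the points. For large $d$, we proceed
differently. We clear denominators in a group ring, as in \cite{rosenberg} and
\cite{angles}, but allow the resulting terms to cancel in part. In Section
\ref{sparse}, an uncertainty principle for Dirichlet characters in characteristic
$p$ shows that one term has many nonzero coefficients. In Sections \ref{inter}
and \ref{bounds}, we show that the other terms can cancel only a fraction of
them.

These results do not reach the expected truth in the variable $p$. For $d=1$, one
expects at the very least that $\lambda(\theta) < p$, and no polynomial bound is
proved here. It would also be of interest to have a bound $o(d)$ for characters
of order prime to $p$, to which the examples of Proposition \ref{sharp} do not
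apply.

\section{Preliminaries} \label{prelim}

\numberwithin{equation}{section}

The material of this section is standard, and we put it in the form that we need.
Let $\fm$ be the maximal ideal of the valuation ring of $\overline{\Q}_p$, and
let $\F$ be the residue field. Let $\mu \subset \Z_p^{\times}$ be the group of
$(p-1)$th roots of unity, and choose a set $R$ of representatives for
$\mu/\{\pm 1\}$ with $1 \in R$. We write
$$
  \theta = \chi\omega^{j+1},
$$
where $\omega$ is the Teichm\"uller character and $\chi$ is primitive of
conductor $d$, extended by zero to the integers not prime to $d$. Since $\theta$
is even, we have $(-1)^j\chi(-1) = -1$. The letter $\ell$ always denotes a prime,
and $\{x\}$ is the fractional part of $x$.

Let $Q = p^{n+1}$ with $n \ge 0$. For $b$ prime to $p$, let $\gamma_n(b)$ be its
image in $\Gamma_n = (\Z/Q\Z)^{\times}/\mu$. Sending $1+T$ to $\gamma_n(1+dp)$
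identifies power series modulo $(1+T)^{p^n}-1$ with elements of the group ring of
$\Gamma_n$. By \cite[Proposition 7.6 and Theorem 7.10]{wash}, the image of
$f(T,\theta)$ is
\begin{equation} \label{stick}
  \xi_n(\theta) = -\frac{1}{dQ} \sum_{\substack{0<b<dQ \\ (b,dp)=1}}
  b\, \theta\omega^{-1}(b)\, \gamma_n(b)^{-1}.
\end{equation}
In particular, $\lambda(\theta) \ge Q/p$ if and only if all coefficients of
$\xi_n(\theta)$ lie in $\fm$. For $a \in \Z/Q\Z$, set
$$
  E(a) = E_Q(a) = \frac{1}{dQ}
  \sum_{\substack{0 \le b < dQ \\ b \equiv a \bmod Q}} b\chi(b).
$$

\begin{lemma2} \label{relation}
If $\lambda(\theta) \ge Q/p$, then $\sum_{\eta \in \mu} \eta^j E(\eta a) \in \fm$
for all nonzero $a \in \Z/Q\Z$.
\end{lemma2}

\begin{proof}
If $a$ is a unit, then the sum is $-\omega^{-j}(a)$ times the coefficient of
$\gamma_n(a)^{-1}$ in $\xi_n(\theta)$. The general case follows by induction on
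$n$, since $E_Q(pa) = \chi(p)E_{Q/p}(a)$.
\end{proof}

Suppose for the moment that $d > 1$, so that $\chi$ sums to zero over a period.
The function
$$
  S(x) = \frac{1}{d}\sum_{i=0}^{d-1} i\chi(x+iQ)
$$
on $\Z$ has $p$-integral values and period $d$, and it satisfies
\begin{equation} \label{Sprop}
  S(x+Q)-S(x) = \chi(x), \qquad E(a) = S(a) \quad \text{for } 0 \le a < Q.
\end{equation}
Replacing $b$ by $dQ-b$ shows that $E(-a) = -\chi(-1)E(a)$ for $a \ne 0$. The
terms for $\eta$ and $-\eta$ in Lemma \ref{relation} are therefore equal, so the
lemma also holds with $\mu$ replaced by $R$ or by $R^{-1}$.

We shall use the relation in two forms. The first involves a step function.

\begin{proposition2} \label{step}
Suppose that $\lambda(\theta) \ge Q/p$, and set $D = \max(d,2)$. There is a
function $h \colon \{0,\ldots,D-1\} \to \F$ with $h(0) \ne h(1)$ such that
$$
  \sum_{\eta \in R} \eta^j\, h\bigl(\lfloor D\{\eta a/Q\} \rfloor\bigr) = 0
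$$
for all nonzero $a \in \Z/Q\Z$.
\end{proposition2}

\begin{proof}
Let $d>1$. The least nonnegative residue of $da$ modulo $Q$ is congruent to
$-Q\lfloor d\{a/Q\} \rfloor$ modulo $d$. Lemma \ref{relation}, applied to $da$,
thus gives the relation with $h(i) = S(-Qi)$. By \eqref{Sprop}, we have
$h(0)-h(1) = \chi(-Q) \ne 0$.

If $d = 1$, then $j$ is odd and $2E(a)-E(2a) = \lfloor 2\{a/Q\} \rfloor$. For
$a \neq 0$, replacing $a$ by $-a$ interchanges the two values $0$ and $1$ of this
function. Applying Lemma \ref{relation} to $a$ and $2a$ and combining the terms
for $\pm\eta$, we obtain the relation with $h(i) = 2i-1$.
\end{proof}

The second form is an identity in $\F[t]/(t^Q-1)$. In this ring, $t^x$ makes
sense for $x \in \Z_p$, and $t \mapsto t^{\eta}$ is an automorphism for each
$\eta \in \mu$. For $d > 1$, set
$$
  \mathcal{E}(t) = \sum_{a=0}^{Q-1} E(a)t^a, \qquad
  P(t) = \sum_{b=0}^{d-1} \chi(b)t^b.
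$$

\begin{proposition2} \label{groupring}
Suppose that $1 < d \le Q$ and $\lambda(\theta) \ge Q/p$. Then there exists
$c \in \F$ such that, in $\F[t]/(t^Q-1)$, we have
$$
  (t^d-1)\mathcal{E}(t) = P(t) \qquad \text{and} \qquad
  \sum_{\eta \in R} \eta^{-j}\mathcal{E}(t^{\eta}) = c.
$$
\end{proposition2}

\begin{proof}
By \eqref{Sprop}, the difference $E(a-d)-E(a)$ is $\chi(a)$ for $0 \le a < d$ and
is zero for $d \le a < Q$. This is the first identity. The second is Lemma
\ref{relation} for the set of representatives $R^{-1}$.
\end{proof}

Finally, write $\chi = \chi_0\rho$, where $\chi_0$ has order prime to $p$ and
$\rho$ has $p$-power order. Let $d_0 \mid d$ be the conductor of $\chi_0$, and set
$\theta_0 = \chi_0\omega^{j+1}$. A prime that divides $d$ but not $d_0$ divides
the conductor of $\rho$, so it is congruent to $1$ modulo $p$. The next lemma is
the analytic form of Kida's formula \cite{kida}; see Sinnott \cite{sinnottRH}.

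\begin{lemma2} \label{kida}
With the convention that $\lambda(1) = -1$, we have
$$
  \lambda(\theta) = \lambda(\theta_0) +
  \sum_{\substack{\ell \mid d,\ \ell \nmid d_0 \\ \chi_0(\ell) = 1}}
  p^{v_p(\ell-1)-1}.
$$
In particular, $\lambda(\theta) \le \lambda(\theta_0) + d$.
\end{lemma2}

\begin{proof}
Let $u = 1+dp$. Multiplying \eqref{stick} by $1-u\gamma_n(u)^{-1}$ gives
$$
  \sum_b \lfloor ub/dQ \rfloor\, \theta\omega^{-1}(b)\,\gamma_n(ub)^{-1},
$$
which is unchanged modulo $\fm$ if $\theta$ is replaced by $\theta_0$ and the
modulus $dQ$ is kept. By the distribution relation for $\{x\}-\frac12$, the same
replacement turns \eqref{stick} into
$$
  \xi_n(\theta_0) \prod_{\ell \mid d,\ \ell \nmid d_0}
  \bigl(1-\chi_0(\ell)\gamma_n(\ell)^{-1}\bigr).
$$
Pass to the limit over $n$ and compare orders of vanishing modulo $\fm$. The
factor $1-u\gamma_n(u)^{-1}$ has order $1$, and its product with
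$\xi_n(\theta_0)$ has order $\lambda(\theta_0)+1$. For $\theta_0 = 1$, the latter
assertion is \cite[Lemma 7.12]{wash}. The factor at $\ell$ has order
$p^{v_p(\ell-1)-1}$ if $\chi_0(\ell) = 1$ and is a unit otherwise.
\end{proof}

\section{The prime aspect} \label{primeaspect}

\numberwithin{equation}{subsection}

\subsection{Structure of the ideal lattice}

Let $\cO = \Z[\mu] \subset \Z_p$, which is the ring of integers of a cyclotomic
field of degree $m$. The ideal $I = \cO \cap Q\Z_p$ satisfies $\cO/I = \Z/Q\Z$.
We give $V = \cO \otimes \R$ the inner product
$$
  \ip{x}{y} = \frac{1}{m}\Tr(x\bar{y}).
$$
The elements of $\mu$ are then unit vectors, and they act on $V$ by isometries.
We write $\det L$ for the covolume of a lattice $L$ in its real span, with
$\det 0 = 1$, and we set $\nu = (\det I)^{1/m}$.

\begin{lemma} \label{det}
We have $\nu \ge Q^{1/m}(e\log p)^{-1/2}$.
\end{lemma}

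\begin{proof}
The formula for the discriminant of $\cO$ \cite[Proposition 2.7]{wash} gives
$$
  \nu^2 = Q^{2/m} \prod_{\ell \mid p-1} \frac{\ell}{\ell-1}\,\ell^{-1/(\ell-1)}
  \ge Q^{2/m} \prod_{\ell \mid p-1} \ell^{-1/\ell},
$$
since $\log\frac{\ell}{\ell-1} \ge \frac{1}{\ell} \ge
\frac{\log \ell}{\ell(\ell-1)}$. For $x>1$, one has
$\sum_{\ell \le x} (\log \ell)/\ell < \log x$ by \cite[(3.24)]{rs}. Separating
the primes at $x = \log p$, we find that
$\sum_{\ell \mid p-1} (\log \ell)/\ell < \log\log p + 1$.
\end{proof}

The following lemma says that $I$ is semistable. It is a well-known consequence
of the theory of Stuhler \cite{stuhler} and Grayson \cite{grayson}.

\begin{lemma} \label{stable}
Every sublattice $L$ of $I$ satisfies $\det L \ge \nu^{\rk L}$.
\end{lemma}

\begin{proof}
As the exterior powers of $I$ are discrete, $(\det L)^{1/\rk L}$ attains a
minimum on the nonzero sublattices of $I$. If $L$ and $L'$ attain it, then so does
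$L+L'$, by the standard inequality
$$
  \det(L+L')\det(L \cap L') \le \det L \cdot \det L'.
$$
Thus, if $L$ attains the minimum, then so does $\sum_{\eta \in \mu} \eta L$. This
is a nonzero ideal of $\cO$ contained in $I$, so it has rank $m$ and determinant
at least $\det I$.
\end{proof}

The reverse Minkowski theorem \cite[Theorem 1.2]{rsd} asserts that if all
sublattices of a lattice $L \subset \R^m$ have determinant at least $1$, then
$$
  \sum_{x \in L} e^{-\pi\tau^2|x|^2} \le \frac{3}{2}
  \qquad \text{for } \tau \ge 10(\log_2 m + 2).
$$
We combine it with Banaszczyk's method of bounding Gaussian tails \cite{ban} to
approximate points of $V$ by points of the dual lattice
$I^* = \{ y \in V \mid \ip{y}{I} \subseteq \Z \}$.

\begin{proposition} \label{cover}
For every $z \in V$, there exists $y \in I^*$ such that
$$
  |\ip{y-z}{\eta}| < 10\log_2^2(4p)\, Q^{-1/m}
$$
for all $\eta \in \mu$.
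\end{proposition}

\begin{proof}
Set $s = 10\log_2(4p)/\nu$ and $r = s\sqrt{\log(3p)/\pi}$. By Lemma \ref{det},
the number $r$ is at most the right-hand side of the desired inequality. By Lemma
\ref{stable}, the reverse Minkowski theorem applies to $\nu^{-1}I$, so the sum of
$e^{-\pi s^2|x|^2}$ over the nonzero $x \in I$ is at most $\frac12$. Poisson
summation gives
$$
  \Theta(z) := \sum_{y \in I^*} e^{-\pi|y-z|^2/s^2}
  = C\sum_{x \in I} e^{-\pi s^2|x|^2}\cos(2\pi\ip{x}{z}),
$$
with $C = s^m\det I$. Hence $C/2 \le \Theta(z) \le 3C/2$ for all $z \in V$.

Let $\eta \in \mu$. If $\ip{y-z}{\eta} \ge r$, then
$|y-z|^2 \ge |y-z-r\eta|^2 + r^2$. The $y$ with this property therefore
contribute at most
$$
  e^{-\pi r^2/s^2}\,\Theta(z+r\eta) \le \frac{C}{2p}
$$
to $\Theta(z)$. As there are only $p-1$ choices of $\eta$, some $y \in I^*$ has
$\ip{y-z}{\eta} < r$ for all of them. Since $\mu = -\mu$, this $y$ is as
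required.
\end{proof}

\subsection{Special points}

The hyperplanes $\ip{z}{\eta} \in \Z$ for $\eta \in \mu$ cut $V$ into cells. We
need two cells that are separated by a single hyperplane and whose widths are
bounded below independently of $p$.

\begin{lemma} \label{modthree}
There is an additive homomorphism $u \colon \cO \to \Z/3\Z$ that is nonzero on
every element of $\mu$.
\end{lemma}

\begin{proof}
The ring $\cO$ is the tensor product of the rings $\Z[\mu_q]$, for $q$ running
over the prime powers exactly dividing $p-1$, and the elements of $\mu$ are pure
tensors of roots of unity. It is thus enough to treat $\Z[\mu_q]$ for $q$ a power
of $\ell$. As a group, this is the quotient of the free abelian group on $\mu_q$
by the sums over the cosets of $\mu_{\ell}$. So we need only $\ell$ nonzero
elements of $\Z/3\Z$ with sum zero. For $\ell = 2$, take $1,-1$. For odd $\ell$,
take $1,1,1$ and $(\ell-3)/2$ pairs $1,-1$.
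\end{proof}

\begin{lemma} \label{cells}
There exist $z_0, z_1 \in V$ with the following property. If $x_0, x_1 \in V$
satisfy $|\ip{x_i-z_i}{\eta}| < \frac19$ for $i \in \{0,1\}$ and all
$\eta \in \mu$, then
$$
  0 < \ip{x_0}{1} < 1 < \ip{x_1}{1} < 2,
$$
and $\lfloor \ip{x_0}{\eta} \rfloor = \lfloor \ip{x_1}{\eta} \rfloor$ for all
$\eta \in \mu$ other than $\pm 1$.
\end{lemma}

\begin{proof}
Take $u$ as in Lemma \ref{modthree}, with its sign chosen so that $u(1) = 1$.
Since $1$ belongs to a $\Z$-basis of $\cO$, we may lift $u$ to a homomorphism
$\tilde{u} \colon \cO \to \Z$ with $\tilde{u}(1) = 4$. Let $z \in V$ represent
$\tilde{u}/3$. Then $\ip{z}{1} = \frac43$, and each $\ip{z}{\eta}$ lies at
distance $\frac13$ from $\Z$. Set $z_0 = z-\frac49$ and $z_1 = z-\frac29$. We
have $\ip{z_0}{1} = \frac89$ and $\ip{z_1}{1} = \frac{10}{9}$, which gives the
first assertion.

If $\eta$ has order $k \ge 3$, then its trace from $\Q(\eta)$ to $\Q$ is $0$ or
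$\pm1$, so $|\ip{1}{\eta}| \le 1/\varphi(k) \le \frac12$. It follows that
$|\ip{x_i-z}{\eta}| < \frac19+\frac29 = \frac13$ for both $i$. Hence both
$\ip{x_i}{\eta}$ have the same integer part as $\ip{z}{\eta}$.
\end{proof}

\subsection{The upper bound}

\begin{theorem} \label{prime}
For every nontrivial even character $\theta$ of conductor $d$ or $dp$, we have
$$
  \lambda(\theta) < \bigl(180\, d\log_2^2(4p)\bigr)^{\varphi(p-1)}.
$$
\end{theorem}

\begin{proof}
Let $Q$ be the least power of $p$ that is at least the right-hand side. If the
theorem fails, then $\lambda(\theta) \ge Q/p$, and we have $D \le 2d$ and $h$ as
in Proposition \ref{step}. By Proposition \ref{cover}, applied to $z_0/D$ and
$z_1/D$, there exist $y_0, y_1 \in I^*$ such that the points $x_i = Dy_i$ satisfy
the hypothesis of Lemma \ref{cells}.

Pairing with $y_i$ defines a homomorphism from $\cO/I = \Z/Q\Z$ to $\R/\Z$.
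Consequently, there exists $a_i \in \Z/Q\Z$ such that
$$
  \ip{y_i}{\eta} \equiv \eta a_i/Q \bmod \Z
$$
for all $\eta \in \mu$. We have $a_i \neq 0$ because $0 < \ip{y_i}{1} < 1$. The
integer $\lfloor D\{\eta a_i/Q\} \rfloor$ is the least nonnegative residue of
$\lfloor \ip{x_i}{\eta} \rfloor$ modulo $D$. It is equal to $i$ for $\eta = 1$,
and it is independent of $i$ for every other $\eta \in R$. Subtracting the
relations of Proposition \ref{step} for $a_0$ and $a_1$ gives $h(0) = h(1)$, a
contradiction.
\end{proof}

\section{The conductor aspect}

\subsection{Sparse multiples of characters} \label{sparse}

In this subsection, $d$ is any positive integer prime to $p$, and
$\chi \colon \Z/d\Z \to \F$ is the reduction of a primitive character modulo $d$
of order prime to $p$. This reduction is again primitive. The \emph{weight}
$w(A)$ of a function $A$ is the number of points at which it is nonzero. For
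$A \colon \Z/d\Z \to \F$, we shall bound from below the weight of the convolution
$$
  (A*\chi)(b) = \sum_{s \in \Z/d\Z} A(s)\chi(b-s).
$$

We use two elementary facts. First, for a $d$th root of unity $\zeta \in \F$, the
Gauss sum $\sum_b \chi(b)\zeta^b$ is nonzero if and only if $\zeta$ is primitive.
This follows from the usual identities in characteristic zero, as $p \nmid d$. In
particular, if $d > 1$ is a power of $\ell$, then $A*\chi = 0$ if and only if $A$
is invariant under translation by the subgroup of order $\ell$.

Second, a nonzero linear combination of $r$ distinct characters
$\Z/\ell\Z \to \F^{\times}$ has weight at least $\ell/r$. Indeed, by the
nonvanishing of Vandermonde determinants, it cannot vanish at $r$ consecutive
points. This is the uncertainty principle of Donoho and Stark \cite{ds}.

We begin with a prime modulus. The argument is in the spirit of the square root
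bound for quadratic residue codes \cite[Chapter 16]{ms}.

\begin{lemma} \label{primecase}
If $d = \ell$ and $B = A*\chi$ is nonzero, then $4w(A)w(B) \ge \ell-1$.
\end{lemma}

\begin{proof}
For a unit $g$, set $A^g(x) = A(x/g)$, and define $B^g$ likewise. Then
$\chi(g)B^g = A^g*\chi$, and convolving with $A$ gives
\begin{equation} \label{commute}
  \chi(g)\, A*B^g = A^g*B.
\end{equation}
Let $Y$ be the set of pairs $(x,y)$ with $A(x)B(y) \ne 0$, and fix
$(x_0,y_0) \in Y$. Evaluating \eqref{commute} at $x_0+gy_0$, we obtain
$$
  \chi(g) \sum_{x+gy = x_0+gy_0} A(x)B(y) = \sum_{gx+y = x_0+gy_0} A(x)B(y).
$$
A pair other than $(x_0,y_0)$ occurs on the left for at most one $g$, and a pair
other than $(y_0,x_0)$ occurs on the right for at most one $g$. Hence, for all
but at most $2|Y|$ units $g$, we have
$$
  \chi(g)A(x_0)B(y_0) = A(y_0)B(x_0).
$$
Since $\chi$ is nontrivial, it takes a given value on at most half of the units.
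Therefore $2|Y| \ge (\ell-1)/2$.
\end{proof}

\begin{lemma} \label{powercase}
If $d = \ell^k$ with $k \ge 2$ and $B = A*\chi$ is nonzero, then
$2w(A)w(B) \ge d$.
\end{lemma}

\begin{proof}
The formula $\psi(x) = \chi(1+\ell^{k-1}x)$ defines a nontrivial character of
$\Z/\ell\Z$. Let $v \le k-1$ be maximal such that the support of $A$ lies in one
residue class modulo $\ell^v$. After a translation, we may suppose that each $s$
in the support has the form $s = \ell^v s'$.

Suppose first that $v = k-1$. Then $B$ vanishes on nonunits, and for a unit $b$
we have
$$
  B(b) = \chi(b)\sum_s A(s)\psi(-s'/b).
$$
The function $x \mapsto \sum_s A(s)\psi(-s'x)$ on $\Z/\ell\Z$ is nonzero at some
$x \ne 0$, and its weight is at least $\ell/w(A)$. It is thus nonzero at no fewer
than $\max(1,\ell/w(A)-1) \ge \ell/(2w(A))$ nonzero points. This proves the lemma
in this case, which includes the case $w(A) = 1$.

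For $v \le k-2$, we use induction on $w(A)$. Write $A = A_1+\cdots+A_r$, where
$r \ge 2$ and the $A_c$ are the nonzero restrictions of $A$ to residue classes
modulo $\ell^{v+1}$. Set $B_c = A_c*\chi$. If some $B_c$ is zero, we may discard
$A_c$ and conclude by induction. Otherwise, we number the classes so that
$w(A_1) \le w(A)/r$. It then suffices to show that $w(B) \ge w(B_1)/r$.

Set $\delta = \ell^{k-1-v}$, fix $b$ with $B_1(b) \ne 0$, and let
$0 \le i < \ell$. If $v = 0$, then
$$
  \chi(b-s+i\delta) = \chi(b-s)\,\psi(i/(b-s))
$$
when $b-s$ is a unit, and the left-hand side is zero otherwise. If $v \ge 1$,
then $b$ is a unit, and the identity
$$
  \frac{(b-s+i\delta)\,b}{(b-s)(b+i\delta)} = 1+\frac{is\delta}{(b-s)(b+i\delta)}
$$
shows that
$$
  \chi(b-s+i\delta) = \frac{\chi(b+i\delta)}{\chi(b)}\,\chi(b-s)\,\psi(is'/b^2).
$$
In both cases, $B(b+i\delta)$ is the product of a nowhere vanishing function of
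$i$ with a sum $\sum_c B_c(b)\psi(i\alpha_c)$. Here $c$ runs over the indices with
$B_c(b) \ne 0$, and the $\alpha_c \in \Z/\ell\Z$ are distinct. Thus
$B(b+i\delta) \ne 0$ for at least $\ell/r$ values of $i$. Summing over $b$ gives
$\ell\, w(B) \ge (\ell/r)\,w(B_1)$, as needed.
\end{proof}

In passing to composite $d$, we must avoid losing a constant factor at each prime
divisor. This is the reason for the exponent in the next statement.

\begin{proposition} \label{uncertainty}
If $A*\chi \ne 0$, then $w(A*\chi) \ge \varphi(d)/w(A)^6$.
\end{proposition}

\begin{proof}
Suppose first that $d$ is a prime power and that $w(A) \le r$. We then have
\begin{equation} \label{local}
  w(A*\chi) \ge \Bigl(\frac{2}{r+1}\Bigr)^6 \varphi(d).
\end{equation}
This is clear for $r = 1$. For $r \ge 2$, it follows from Lemmas \ref{primecase}
and \ref{powercase}, since $4r \le ((r+1)/2)^6$.

We now use induction on the number of primes dividing $d$, the case $d = 1$ being
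trivial. Write $d = qd'$ with $q>1$ a power of $\ell$ and $\ell \nmid d'$, and
factor $\chi = \chi_1\chi_2$ accordingly. We regard $A$ as a family of functions
$A_x$ on $\Z/d'\Z$, indexed by $x \in \Z/q\Z$, and we set $C_x = A_x*\chi_2$. For
$y \in \Z/d'\Z$, the restriction of $A*\chi$ to $\Z/q\Z \times \{y\}$ is the
convolution of $x \mapsto C_x(y)$ with $\chi_1$.

Let $G$ be the subgroup of order $\ell$ in $\Z/q\Z$. In each coset of $G$, choose
an element at which $w(A_x)$ is least, and let $x^*$ denote the element chosen in
the coset of $x$. Set
$$
  X = \{ x \in \Z/q\Z \mid C_x \ne C_{x^*} \}
$$
and $r = |X|$. As $A*\chi \ne 0$, we have $r \ge 1$. Take $z \in X$ with $w(A_z)$
least. Since $z^* \notin X$ and $w(A_{z^*}) \le w(A_z)$, we have
$$
  w(A) \ge r\,w(A_z)+w(A_{z^*}) \ge \frac{r+1}{2}\bigl(w(A_z)+w(A_{z^*})\bigr).
$$
The inductive hypothesis, applied to $A_z-A_{z^*}$, therefore gives
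\begin{equation} \label{columns}
  w(C_z-C_{z^*}) \ge \Bigl(\frac{r+1}{2w(A)}\Bigr)^6\varphi(d').
\end{equation}

Let $y$ lie in the support of $C_z-C_{z^*}$. The function
$x \mapsto C_x(y)-C_{x^*}(y)$ has weight at most $r$. It is not $G$-invariant,
being nonzero at $z$ and zero at $z^*$, and it has the same convolution with
$\chi_1$ as $x \mapsto C_x(y)$. By \eqref{local}, that convolution has weight at
least $(2/(r+1))^6\varphi(q)$. Multiplying by \eqref{columns} completes the
induction.
\end{proof}

\subsection{Intersections of progressions} \label{inter}

Next, we show that the support of $P(t)$ has little overlap with any translate of
the support of $P(t^{\eta})$.

\begin{lemma} \label{overlap}
Let $H \ge 1$, and suppose that $d \ge H$ and $Q \ge \max(Hd,(2H)^m)$. Let
$\eta \in \mu$ with $\eta \ne \pm1$, and let $x \in \Z/Q\Z$. The number of pairs
of integers $(b,b')$ with
$$
  0 \le b, b' < d, \qquad (b,d) = 1, \qquad b-\eta b' \equiv x \bmod Q
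$$
is at most $72H^{-1/2}\varphi(d)$.
\end{lemma}

\begin{proof}
Let $g$ be squarefree. By inclusion and exclusion, among at most $M$ consecutive
terms of an arithmetic progression with difference prime to $g$, the number prime
to $g$ is at most
\begin{equation} \label{sieve}
  \frac{\varphi(g)}{g}M+\prod_{\ell \mid g} 2
  \le \frac{\varphi(g)}{g}\bigl(M+6\sqrt{g}\bigr).
\end{equation}
For the inequality, note that $2\sqrt{\ell}/(\ell-1)$ is less than $1$ for
$\ell \ge 7$ and that its product over $\ell \le 5$ is less than $6$.

The pairs $(u,v) \in \Z^2$ with $u \equiv \eta v \bmod Q$ form a lattice of
determinant $Q$. Choose a nonzero $(u,v)$ in it with $\beta = \max(|u|,|v|)$
least. Minkowski's theorem gives $\beta \le \sqrt{Q}$, from which it follows that
$u \ne 0$. Since $\eta$ is irrational, $u-\eta v$ is a nonzero element of $I$.
Its norm is divisible by $Q$ and at most $(2\beta)^m$ in absolute value, so
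$\beta \ge H$. Extend $(u,v)$ to a basis of the lattice by a vector $(u',v')$. The
lattice projects onto $\Z$ in the first coordinate, so $u$ and $u'$ are coprime.

The solutions of the congruence in the lemma have the form
$$
  (b,b') = (b_0,b_0')+i(u,v)+i'(u',v')
$$
with $i,i' \in \Z$. On the square $[0,d)^2$, the quantity $vb-ub'$ varies by at
most $2\beta d$, and it is a constant plus $\pm i'Q$. So $i'$ is confined to at
most $1+2\beta d/Q$ consecutive integers. For each $i'$, the integer $i$ is
confined to at most $1+d/\beta$ consecutive integers.

Let $d_1$ be the product of the primes dividing both $d$ and $u$, and let $d_2$
be the product of the other primes dividing $d$. Whether $b$ is prime to $d_1$
depends only on $i'$. We apply \eqref{sieve} first to $i'$ with $g = d_1$ and then
to $i$ with $g = d_2$. The number of pairs is at most
$$
  \frac{\varphi(d)}{d}\Bigl(\frac{2\beta d}{Q}+7\sqrt{d_1}\Bigr)
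  \Bigl(\frac{d}{\beta}+7\sqrt{d_2}\Bigr)
  \le \varphi(d)\Bigl(\frac{2d}{Q}+14\sqrt{\frac{d}{Q}}
  +\frac{7}{\sqrt{\beta}}+\frac{49}{\sqrt{d}}\Bigr),
$$
where we have used that $d_1 \le \beta \le \sqrt{Q}$ and $d_1d_2 \le d$. Each of
$Q/d$, $\beta$, and $d$ is at least $H$, and the lemma follows.
\end{proof}

\subsection{Upper and lower bounds} \label{bounds}

We return to the character $\theta = \chi\omega^{j+1}$ and set
$$
  N = \frac{p-1}{2}, \qquad H = 2^{20N}.
$$
For a Laurent polynomial or an element of $\F[t]/(t^Q-1)$, we use $w$ to denote
the number of nonzero coefficients. For $x \in \Z/Q\Z$, we let $\|x\|$ be the
least absolute value of an integer representing $x$.

\begin{proposition} \label{tame}
Suppose that $\chi$ has order prime to $p$ and that $d \ge H$. If
$Q \ge \max(Hd,(2H)^m)$, then $\lambda(\theta) < Q/p$.
\end{proposition}

\begin{proof}
Suppose that $\lambda(\theta) \ge Q/p$. Set $R' = R \setminus \{1\}$ and
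$K = N2^N$. We will multiply the relation of Proposition \ref{groupring} by
$(t^d-1)\Pi$, where
$$
  \Pi = \prod_{\eta \in R'} (1-t^{k_{\eta}d\eta})
$$
for integers $1 \le k_{\eta} \le K$ that we now choose.

Call $\eta \in R'$ \emph{short} if $\|kd\eta\| < d$ for some $1 \le k \le K$, and
\emph{long} otherwise. For short $\eta$, let $k_{\eta}$ be such a $k$, and let
$s_{\eta}$ be an integer representing $k_{\eta}d\eta$ with $|s_{\eta}| < d$. Since
$K < Q$ and $d\eta$ is a unit modulo $Q$, we have $s_{\eta} \ne 0$. Define
$$
  A = \prod_{\eta \text{ short}} (1-t^{s_{\eta}}) \in \F[t,t^{-1}].
$$
Neither $A$ nor $P$ vanishes at a primitive $d$th root of unity, so $AP$ is
nonzero modulo $t^d-1$. Reduction modulo $t^d-1$ does not increase weights, and
$w(A) \le 2^{N-1}$. Proposition \ref{uncertainty} therefore gives
\begin{equation} \label{lower}
  w(AP) \ge 64 \cdot 2^{-6N}\varphi(d).
\end{equation}
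The exponents of $AP$ lie in a set $J$ of $Nd$ consecutive integers, and these
are distinct modulo $Q$.

For long $\eta$, the residues $kd\eta$ with $1 \le k \le K$ are at distance at
least $d$ from one another. Hence, for any $x$, at most $2N$ of them satisfy
$\|x+kd\eta\| < Nd$. We choose the $k_{\eta}$ for long $\eta$ one at a time so
that every nonempty sum $\sigma$ of residues $k_{\eta}d\eta$ for distinct long
$\eta$ has $\|\sigma\| \ge Nd$. This is possible because each step excludes at
most $2N \cdot 2^{N-2} < K$ values. With this choice, $\Pi P$ is the sum of $AP$
and terms $\pm t^{\sigma}AP$ whose exponents avoid $J$ modulo $Q$. Thus every
exponent of $AP$ is, modulo $Q$, an exponent of $\Pi P$.

Now, the first identity of Proposition \ref{groupring} gives
$$
  (1-t^{kd\eta})\,\mathcal{E}(t^{\eta})
  = -(1+t^{d\eta}+\cdots+t^{(k-1)d\eta})\,P(t^{\eta}).
$$
Multiplying the second identity by $(t^d-1)\Pi$, we therefore obtain
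$$
  \Pi P = c\,(t^d-1)\Pi+\sum_{\eta \in R'} \Pi_{\eta}P(t^{\eta})
$$
in $\F[t]/(t^Q-1)$, where $w(\Pi_{\eta}) \le 2^{N-1}K$. The first term on the
right has weight at most $2^N$. Each exponent of $AP$ has the form $s+b$, with
$s$ an exponent of $A$ and $b \in [0,d)$ prime to $d$. With at most $2^N$
exceptions, it must also be congruent modulo $Q$ to $s'+\eta b'$ for some
$\eta \in R'$, some exponent $s'$ of $\Pi_{\eta}$, and some $b' \in [0,d)$.

There are at most $2^{N-1} \cdot N \cdot 2^{N-1}K = N^22^{3N-2}$ triples
$(s,\eta,s')$, and Lemma \ref{overlap} bounds the number of $b$ for each of them.
It follows that
$$
  w(AP) \le 2^N+18N^2\,2^{-7N}\varphi(d).
$$
We have $N^2 \le 2^{N+1}$, and $\varphi(d) \ge \sqrt{d} \ge 2^{10N}$ as $d > 6$.
The right-hand side is thus at most $37 \cdot 2^{-6N}\varphi(d)$, contradicting
\eqref{lower}.
\end{proof}

We can now prove the main result.

\begin{theorem} \label{linear}
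For every nontrivial even character $\theta$ of conductor $d$ or $dp$, we have
$$
  \lambda(\theta) < 2^{10p}\,d+2^{11p\,\varphi(p-1)}.
$$
\end{theorem}

\begin{proof}
Note that $H = 2^{10p-10}$. By Lemma \ref{kida}, it suffices to show that
$$
  \lambda(\theta_0) < Hd_0+2^{11pm},
$$
and we may suppose that $\theta_0 \ne 1$. If $d_0 < H$, then this follows from
Theorem \ref{prime}, since $180\log_2^2(4p) \le 2^{p+10}$. If $d_0 \ge H$, let $Q$
be the least power of $p$ that is at least $\max(Hd_0,(2H)^m)$. Proposition
\ref{tame} then gives
$$
  \lambda(\theta_0) < Q/p < \max(Hd_0,(2H)^m),
$$
which is enough.
\end{proof}

For a number field $F$, let $\lambda_p(F)$ be the $\lambda$-invariant in
Iwasawa's formula for the class numbers in the cyclotomic $\Z_p$-extension of
$F$.

\begin{corollary} \label{fields}
If $F$ is an abelian field of conductor $f_F$, then
$$
  \lambda_p(F) \le (p-1)[F:\Q] \cdot
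  \min\Bigl(2^{10p}f_F+2^{11pm},\ \bigl(180f_F\log_2^2(4p)\bigr)^m\Bigr).
$$
In the minimum, $f_F$ may be replaced by its prime-to-$p$ part.
\end{corollary}

\begin{proof}
There is an abelian field $F'$ containing $\mu_p$, of conductor not divisible by
$p^2$, that has the same cyclotomic $\Z_p$-extension as $F(\mu_p)$. Its degree is
at most $(p-1)[F:\Q]$, and its conductor has the same prime-to-$p$ part as $f_F$.
Since $[F(\mu_p):F]$ is prime to $p$, we have $\lambda_p(F) \le \lambda_p(F')$.
Kummer duality gives $\lambda_p^+(F') \le \lambda_p^-(F')$, and the analytic
class number formula identifies $\lambda_p^-(F')$ with the sum of
$\lambda(\theta)$ over the nontrivial even characters $\theta$ of $F'$ (see
\cite[Chapters 7 and 13]{wash}). There are fewer than $[F':\Q]/2$ of these, and
Theorems \ref{prime} and \ref{linear} apply to each.
\end{proof}

Finally, we compare Theorem \ref{linear} with the lower bounds that come from
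Kida's formula. Let $\kappa_p$ be the infimum of the real numbers $\kappa$ such
that $\lambda(\theta) = O(d^{\kappa})$ as $\theta$ varies with $p$ fixed. Let
$\ell_n$ be the least prime congruent to $1$ modulo $p^n$.

\begin{proposition} \label{sharp}
We have
$$
  0 < \limsup_{n \to \infty} \frac{n\log p}{\log \ell_n} \le \kappa_p \le 1.
$$
In particular, $\kappa_p = 1$ if, for every $\epsilon > 0$, one has
$\ell_n \le p^{(1+\epsilon)n}$ for infinitely many $n$.
\end{proposition}

\begin{proof}
The first inequality follows from Linnik's theorem that $\ell_n = O(p^{Ln})$ for
an absolute constant $L$ \cite[Chapter 18]{ik}, and the last follows from Theorem
\ref{linear}. For the middle one, let $\theta$ have order $p$ and conductor
$\ell_n$. Then $\theta$ is even and $\theta_0 = 1$, so Lemma \ref{kida} gives
$\lambda(\theta) \ge p^{n-1}-1$.
\end{proof}

\begin{remark}
The hypothesis on $\ell_n$ is a weak form of the conjecture that the least prime
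in a reduced residue class modulo $q$ is $O_{\epsilon}(q^{1+\epsilon})$. It is
used only for the equality $\kappa_p = 1$. All of the upper bounds in this paper
are unconditional.
\end{remark}

\end{document}
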